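\documentclass[oneside,reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{{\bf Remark}}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blow-up of all azimuthal fields in viscous Hall-MHD]{Singularity formation for all azimuthal magnetic fields in the viscous Hall-MHD equations without resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every smooth axisymmetric solution of the viscous, non-resistive Hall-MHD system on $\R^3$ with a nonzero azimuthal magnetic field blows up in finite time, whatever the size and shape of the data. The solution is unique among all finite energy weak solutions until it blows up, and its $H^m$ norm becomes unbounded for every $m>\frac32$. Within the symmetry class there is no global weak solution in $H^m$ for $m\geq\frac12$, and the exponent $\frac12$ is optimal. Without viscosity, blow-up occurs for an open dense set of swirl-free data, but not for all of them: we construct smooth travelling waves with a compactly supported azimuthal magnetic field.
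\end{abstract}

\section{Introduction and main results}

This paper is concerned with the breakdown of solutions to the incompressible Hall-MHD equations without resistivity,
\begin{equation}\label{hmhd}
\begin{cases}
\p_t u+u\cdot\nabla u+\nabla p=(\nabla\times B)\times B+\nu\Delta u,\\
\p_t B-\nabla\times(u\times B)+\nabla\times((\nabla\times B)\times B)=0,\\
\dv u=\dv B=0,
\end{cases}
\end{equation}
for the velocity $u$ and the magnetic field $B$ on $\R^3$, with viscosity $\nu\geq0$. We write $U=(u,B)$ and prescribe $U(0)=U_0=(u_0,B_0)$.

The model goes back to Lighthill \cite{Lig}; see \cite{ADFL} for a derivation and \cite{CDL} for the Cauchy problem with resistivity. For axisymmetric flows with an azimuthal magnetic field, the Hall term reduces to a Burgers nonlinearity, and shocks were predicted numerically in \cite{DRG}. Chae and Weng \cite{CW} proved that \eqref{hmhd} is not globally well-posed in $H^m$ for $m>\frac72$. They showed that, if the problem is locally well-posed, then data which are steep enough at a point of the symmetry axis produce a singularity on the axis. They left open whether singularities can form off the axis.

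Local existence in the symmetry class is now known \cite{JKL,Li,JO2,Zhu}, and Yang and Zhou \cite{YZ} obtained lower bounds for the lifespan when the magnetic gradient is small. Outside this class, Jeong and Oh \cite{JO1,JO2} proved strong ill-posedness in $H^m$ for $m>\frac72$. Zhu \cite{Zhu} found symmetric solutions with norm inflation of $B$ in $H^m$, for $1<m<\frac72$ if $\nu=0$ and for $1<m<\frac32$ if $\nu>0$. On the other hand, viscous swirl-free solutions are globally smooth if the Hall term is removed \cite{Lei} or resistivity is added \cite{FHN}. Our aim is to decide \emph{which} symmetric data blow up, and in which spaces.

We now fix the setting. Let $(r,\theta,z)$ be cylindrical coordinates, and put $v^\perp=(-v_2,v_1,0)$, so that $x^\perp=re_\theta$. A pair $U$ of divergence free fields is called \emph{symmetric} if
\[
u=u_r(r,z)e_r+u_\theta(r,z)e_\theta+u_z(r,z)e_z,\qquad B=b_\theta(r,z)e_\theta=\Pi(r,z)\,x^\perp ,
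\]
and \emph{swirl-free} if in addition $u_\theta=0$. For symmetric solutions $\Pi=b_\theta/r$ satisfies
\begin{equation}\label{Pi}
\p_t\Pi+u\cdot\nabla\Pi-2\Pi\p_z\Pi=0 .
\end{equation}
In the swirl-free case $\omega=\nabla\times u=\Omega x^\perp$, and
\begin{equation}\label{Om}
\p_t\Omega+u\cdot\nabla\Omega+2\Pi\p_z\Pi=\nu\Big(\p_r^2+\frac3r\p_r+\p_z^2\Big)\Omega .
\end{equation}
Symmetric data in $H^\infty=\bigcap_sH^s(\R^3)$ generate a maximal smooth symmetric solution (Lemma \ref{local}), whose lifespan we denote by $T^*$.

We write $\|\cdot\|_p$ for the $L^p(\R^3)$ norm and $E=\|U_0\|_2^2$. For $V=(v,h)$ let
\[
q(U;V)=\int (u\otimes u-B\otimes B):\nabla v+(u\times B)\cdot(\nabla\times h)+(B\otimes B):\nabla(\nabla\times h)\,dx .
\]
A \emph{weak solution} on $[0,T)$ is a weakly continuous map $t\mapsto U(t)\in L^2$, with divergence free values, such that for all $t<T$
\begin{gather}
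\|U(t)\|_2^2+2\nu\int_0^t\|\nabla u\|_2^2\,ds\leq E,\label{energy}\\
\langle U(t),V(t)\rangle-\langle U_0,V(0)\rangle=\int_0^t\langle U,\p_tV\rangle+q(U;V)-\nu\langle\nabla u,\nabla v\rangle\,ds\label{weak}
\end{gather}
for all divergence free $V\in C^1([0,T);H^4)$. The terms containing $\nu$ are omitted if $\nu=0$. No symmetry is included in this definition.

The system is invariant under rotations, and under $U\mapsto(\mathsf Ru(\mathsf Rx),-\mathsf RB(\mathsf Rx))$ for any reflection $\mathsf R$. The reflection in $z$ changes the sign of $\Pi$, so if $B_0\not\equiv0$ we may assume that $\Pi_0>0$ on a set of positive measure. Put $A_\la(t)=\{x:\Pi(t,x)>\la\}$ and $A_\la=A_\la(0)$. For any $z_0\in\R$ and $0<\la<\mu$ with $|A_\mu|>0$, let
\begin{equation}\label{alpha}
\alpha=(\mu-\la)|A_\mu|,\qquad D=\int_{A_\la}|z-z_0|\,dx .
\end{equation}
For data in $H^\infty$ the set $A_\la$ is bounded, so $D<\infty$.

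\begin{theorem}[Viscous case]\label{A}
Let $\nu>0$, and let $U_0\in H^\infty$ be symmetric with $B_0\not\equiv0$. Then
\begin{equation}\label{life}
T^*\leq\frac{2D}{\alpha}+\frac{|A_\la|^{5/3}E}{2\nu\alpha^2}<\infty .
\end{equation}
Every weak solution with data $U_0$ coincides with the smooth solution for $t<T^*$, and
\begin{equation}\label{blow}
\limsup_{t\to T^*}\big(\|u(t)\|_{H^1}+\|B(t)\|_{H^m}\big)=\infty\qquad\text{for every } m>\tfrac32 .
\end{equation}
If $U_0$ is swirl-free, then $\|u\|_{H^1}+\|u\|_{W^{1,\infty}}+\|B\|_\infty$ is bounded on $[0,T^*)$, so it is $\|B\|_{H^m}$ that blows up.
\end{theorem}

\begin{remark}
The field $B_0$ may vanish near the axis. In the swirl-free case it then does so up to time $T^*$, and the singularity forms off the axis. For the data $\e U_0$, \eqref{life} and Lemma \ref{local} give $c/\e\leq T^*\leq C/\e$ as $\e\to0$, so \eqref{life} has the right order.
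\end{remark}

\begin{remark}
One cannot replace ``azimuthal'' by ``axisymmetric''. Gavrilov \cite{Gav} constructed a nonzero axisymmetric steady Euler flow $v\in C_c^\infty(\R^3)$, and $(u,B)=(0,v)$ is a steady solution of \eqref{hmhd} for every $\nu$.
\end{remark}

The next result finds the exact Sobolev regularity with which a symmetric solution can survive for all time.

\begin{theorem}[Viscous case, sharp threshold]\label{B}
Let $\nu>0$.
\begin{enumerate}
\item[(i)] Let $U_0\in L^2$ be symmetric, with $0\not\equiv\Pi_0\in L^2$. There is no global symmetric weak solution with $B\in L^2_{\loc}([0,\infty);H^{1/2})$. If $U_0$ is swirl-free, then for each $m\geq\frac12$ either existence or uniqueness fails in the class of all weak solutions in $L^\infty_{\loc}([0,\infty);H^m)$. Thus \eqref{hmhd} is not globally well-posed in $H^m$ for any $m\geq\frac12$.
\item[(ii)] Let $U_0\in H^\infty$ be swirl-free, with $B_0$ compactly supported. There is a global swirl-free weak solution with $u\in L^\infty_{\loc}([0,\infty);H^1\cap W^{1,\infty})$ and $B\in L^\infty_{\loc}([0,\infty);BV\cap L^\infty)$. It belongs to $L^\infty_{\loc}([0,\infty);H^m)$ for every $m<\frac12$.
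\end{enumerate}
\end{theorem}

Without viscosity, the statement that every nonzero field blows up is false, but it remains true generically. Let $\mathcal X$ be the space of swirl-free pairs in $H^\infty$, with the topology of $H^\infty$.

\begin{theorem}[Inviscid case]\label{C}
Let $\nu=0$.
\begin{enumerate}
\item[(i)] Let $U_0\in H^\infty$ be symmetric. Every weak solution coincides with the smooth solution for $t<T^*$. If $T^*<\infty$, then $\limsup_{t\to T^*}\|U(t)\|_{H^m}=\infty$ for every $m>\frac52$. If
\begin{equation}\label{crit}
\alpha>(|A_\la|E)^{1/2},
\end{equation}
then $T^*\leq D/\big(\alpha-(|A_\la|E)^{1/2}\big)$.
\item[(ii)] The set of data with $T^*<\infty$ contains an open dense subset of $\mathcal X$.
\item[(iii)] There are $U_0\in\mathcal X$, arbitrarily close to $0$, with $B_0\not\equiv0$ and with $B_0$ and $\nabla\times u_0$ compactly supported, such that $U_0(x-cte_z)$ solves \eqref{hmhd} for some $c>0$.
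\end{enumerate}
\end{theorem}

The data in (iii) are thus globally smooth for $\nu=0$ and blow up for every $\nu>0$. The blow-up results also have a consequence for data without any symmetry.

\begin{corollary}\label{D}
Let $\nu>0$ and $m>\frac32$, or $\nu=0$ and $m>\frac52$. For a residual set of divergence free data in $H^m\times H^m$, there is no weak solution in $L^\infty(0,\delta;H^m)$ for any $\delta>0$.
\end{corollary}

For $m\leq\frac72$ this follows from Theorems \ref{A} and \ref{C}. For $m>\frac72$ it rests on the theorem of Jeong and Oh \cite{JO2}.

\begin{remark}
Two questions are not settled here. For $\nu>0$ and $\frac12\leq m\leq\frac32$ we do not exclude a global $H^m$ solution that loses its symmetry after time $T^*$. For $\nu=0$ we do not describe the exceptional set of global data.
\end{remark}

The argument of \cite{CW} follows $\p_z\Pi$ along the axis. We follow the sets $A_\la(t)$ instead, as in the kinetic formulation of conservation laws \cite{Bre,LPT}. The set $A_\la(t)$ is carried by the divergence free field $u-2\la e_z$. By \eqref{energy}, $u$ displaces it on average by only $O(\sqrt t)$ when $\nu>0$. So $A_\la(t)$ and $A_\mu(t)$ drift apart, which is incompatible with $A_\mu(t)\subset A_\la(t)$.

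Section \ref{s2} contains the a priori estimates. The blow-up statements are proved in Section \ref{s3}, and the global solutions are constructed in Section \ref{s4}.

\section{Some a priori estimates}\label{s2}

\subsection{Smooth solutions and uniqueness}
For smooth symmetric pairs,
\[
B\cdot\nabla B=\Pi B^\perp,\qquad B\cdot\nabla u=\Pi u^\perp,\qquad \nabla\times((\nabla\times B)\times B)=-2\Pi\p_zB=-\p_z(\Pi B).
\]
Following Li \cite{Li}, we treat $\Pi$ as an additional unknown and consider
\begin{equation}\label{ext}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla\tilde p-\nu\Delta u=\Pi B^\perp,\qquad\dv u=0,\\
\p_tB+(u-2\Pi e_z)\cdot\nabla B-\kappa\p_z^2B=\Pi u^\perp,\\
\p_t\Pi+(u-2\Pi e_z)\cdot\nabla\Pi-\kappa\p_z^2\Pi=0 .
\end{cases}
\end{equation}
The parameter $\kappa\geq0$ is zero everywhere except in the construction of Section \ref{s41}.

\begin{lemma}\label{local}
Let $U_0\in H^\infty$ be symmetric. Then \eqref{ext} has a unique maximal solution in $C^1([0,T^*);H^\infty)$, and $T^*\geq c/\|U_0\|_{H^4}$. It is symmetric with $B=\Pi x^\perp$, and swirl-free if $U_0$ is. It solves \eqref{hmhd} with $\kappa\p_z^2B$ added to the right side of the second equation. It satisfies \eqref{energy} and, for $2\leq p\leq\infty$,
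\begin{equation}\label{Lp}
\|\Pi(t)\|_p\leq\|\Pi_0\|_p,\qquad \|B(t)\|_p\leq\|B_0\|_p+\|\Pi_0\|_\infty\int_0^t\|u\|_p\,ds .
\end{equation}
If $T^*<\infty$, then $\|\nabla u\|_\infty+\|\nabla\Pi\|_\infty$ is unbounded on $[0,T^*)$.
\end{lemma}

\begin{proof}
Let $j_z=(\nabla\times B_0)\cdot e_z=2\Pi_0+r\p_r\Pi_0$. Then $\Pi_0(x)=\int_0^1\tau j_z(\tau x_1,\tau x_2,z)\,d\tau$, whence $\|\Pi_0\|_{H^s}\leq C\|B_0\|_{H^{s+1}}$ for integers $s\geq0$.

System \eqref{ext} consists of transport-diffusion equations with quadratic terms of order zero. For integers $s\geq3$ the usual commutator estimate gives
\[
\frac d{dt}\|(u,B,\Pi)\|_{H^s}\leq C_s\|(u,B,\Pi)\|_{W^{1,\infty}}\|(u,B,\Pi)\|_{H^s}.
\]
The classical energy method then yields existence, uniqueness, the lower bound on $T^*$, and continuation as long as the $W^{1,\infty}$ norm is bounded. By uniqueness the solution inherits the invariance of the data under rotations about the axis and, in the swirl-free case, under $x_2\mapsto-x_2$.

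The difference $w=B-\Pi x^\perp$ grows at most linearly and solves $\p_tw+(u-2\Pi e_z)\cdot\nabla w=\kappa\p_z^2w$ with zero data. So $w=0$, which gives the equations for $U$ and then \eqref{energy}. Since $\Pi\p_z|\Pi|^p$ and $\Pi\p_z|B|^p$ are exact $z$-derivatives, \eqref{Lp} follows from $L^p$ estimates and, for $p=\infty$, the maximum principle. Finally, if $\nabla u$ and $\nabla\Pi$ are bounded on a finite interval, then so is $u$ by \eqref{energy}, so is $B$ by \eqref{Lp}, and so is $\nabla B$ by the differentiated equation.
\end{proof}

The next lemma is the relative energy argument; for Hall-MHD compare \cite{DS} and the linearized energy identities in \cite{JO1}.

\begin{lemma}\label{ws}
Let $\nu\geq0$. Every weak solution $\tilde U$ with the data of Lemma \ref{local} equals the smooth solution $U$ for $t<T^*$.
\end{lemma}

\begin{proof}
Integration by parts shows that $q(V;V)=0$ for divergence free $V\in H^\infty$, and that $q(U;V)=\langle Q(U),V\rangle$ for some divergence free $Q(U)\in H^\infty$. Let $q(\cdot,\cdot\,;V)$ be the symmetric bilinear form associated with $q(\cdot\,;V)$. Differentiating $q(U+\e V;U+\e V)=0$ at $\e=0$ gives
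\[
2q(U,V;U)+\langle Q(U),V\rangle=0,
\]
and this extends to divergence free $V\in L^2$. With $W=\tilde U-U$ we get $q(\tilde U;U)+\langle Q(U),\tilde U\rangle=q(W;U)$. Hence \eqref{weak} for $\tilde U$, tested with $U$, reads
\[
\langle\tilde U(t),U(t)\rangle=E+\int_0^tq(W;U)-2\nu\langle\nabla\tilde u,\nabla u\rangle\,ds .
\]
Together with \eqref{energy} for $U$ and $\tilde U$, this gives
\[
\|W(t)\|_2^2\leq2\int_0^t|q(W;U)|\,ds\leq C\int_0^t\|U\|_{W^{2,\infty}}\|W\|_2^2\,ds .
\]
So $W=0$ by Gronwall's inequality.
\end{proof}

\subsection{Transport of the level sets}
In this subsection $\nu\geq0$, and $U$ is a symmetric weak solution on $[0,T)$ with
\begin{equation}\label{hyp}
u\in L^2_{\loc}([0,T);H^1),\qquad B\in L^2_{\loc}([0,T);H^{1/2}),\qquad\Pi_0\in L^2 .
\end{equation}
The smooth solution satisfies \eqref{hyp} with $T=T^*$.

\begin{lemma}\label{level}
For $\la>0$, $t<T$ and every bounded Lipschitz function $\chi$ on $\R$,
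\begin{equation}\label{transport}
\int_{A_\la(t)}\chi(z+2\la t)\,dx-\int_{A_\la}\chi(z)\,dx=\int_0^t\!\!\int_{A_\la(s)}u_z\,\chi'(z+2\la s)\,dx\,ds .
\end{equation}
In particular $|A_\la(t)|=|A_\la|<\infty$.
\end{lemma}

\begin{proof}
Take $V=(0,\zeta e_\theta/r)$ in \eqref{weak}, with $\zeta(r,z)$ smooth and compactly supported in $\{r>0\}$. Then $\nabla\times h=(-\p_z\zeta\,e_r+\p_r\zeta\,e_z)/r$, and we obtain
\[
\p_t\Pi+\dv(u\Pi)-\p_z\Pi^2=0\qquad\text{weakly in }\{r>0\}.
\]
Let a subscript $\e$ denote convolution in $x$ with a standard mollifier $\rho_\e$. On compact subsets of $\{r>0\}$,
\[
\p_t\Pi_\e+u\cdot\nabla\Pi_\e-\p_z(\Pi_\e)^2=\big[u\cdot\nabla\Pi_\e-\dv(u\Pi)_\e\big]+\p_z\big[(\Pi^2)_\e-(\Pi_\e)^2\big].
\]
The first term on the right tends to $0$ in $L^1_{\loc}$ by the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL}, because $u\in L^2_tH^1$ and $\Pi\in L^2_tL^2_{\loc}$. In the spirit of \cite{CET}, we write the second term as
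\[
\int\p_z\rho_\e(y)\big(\Pi(x-y)-\Pi_\e(x)\big)^2dy .
\]
Let $g\in L^2_tH^{1/2}$ be $\Pi$ times a cutoff function equal to $1$ near the compact set. The $L^1_x$ norm of this term on that set is at most
\[
C\e^{-1}\sup_{|y|\leq2\e}\|g(\cdot+y)-g\|_2^2\leq C\int\min(\e|\xi|^2,\e^{-1})|\hat g(\xi)|^2d\xi .
\]
As $\min(\e|\xi|^2,\e^{-1})\leq|\xi|$, this tends to $0$ in $L^1_t$ by dominated convergence.

Let $F$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\la]$ and to $1$ on $[\la+\frac1n,\infty)$, and let $G(s)=\int_{-\infty}^s2\sigma F'(\sigma)\,d\sigma$. Multiplying by $F'(\Pi_\e)$ and letting $\e\to0$ gives
\[
\p_tF(\Pi)+\dv(uF(\Pi))-\p_zG(\Pi)=0\qquad\text{in }\{r>0\}.
\]
This holds in integrated form between $0$ and every $t<T$, since $\Pi_\e$ is continuous in time and $\Pi_\e(t)\to\Pi(t)$ in $L^2_{\loc}$ for every $t$. As $n\to\infty$, $F\to1_{(\la,\infty)}$ and $G\to2\la1_{(\la,\infty)}$ pointwise and boundedly. Therefore
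\begin{equation}\label{phi}
\int_{A_\la(t)}\phi(x+2\la te_z)\,dx-\int_{A_\la}\phi\,dx=\int_0^t\!\!\int_{A_\la(s)}u\cdot\nabla\phi(x+2\la se_z)\,dx\,ds
\end{equation}
for $\phi\in C_c^\infty(\{r>0\})$. For $\phi\in C_c^\infty(\R^3)$, cutting off the region $r<\delta$ produces an error at most $C\int_0^t\|u\|_{L^2(r<2\delta)}ds+C\delta^2$, which tends to $0$. So \eqref{phi} holds for such $\phi$, and by density for $\phi\in L^1\cap H^1$.

Take $\phi=e^{-|x|/R}$, and let $m_R(t)$ be the first integral in \eqref{phi}. Then $m_R(t)\leq m_R(0)+R^{-1}E^{1/2}\int_0^tm_R^{1/2}ds$, so $m_R(t)^{1/2}\leq m_R(0)^{1/2}+tE^{1/2}/(2R)$. Letting $R\to\infty$ gives $|A_\la(t)|\leq|A_\la|<\infty$. Now \eqref{transport} follows by taking $\phi=\chi(z)e^{-|x|/R}$ and letting $R\to\infty$.
\end{proof}

\begin{lemma}\label{key}
Let $0<\la<\mu$, $0<t<T$, $L=2(\mu-\la)t$, and let $S\subset\R^3$ be a measurable set containing $\{|z-z_0|\leq4\mu t\}$. Then
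\begin{equation}\label{main}
(\mu-\la)\,t\,|A_\mu\cap S|\leq\int_{A_\la\cap S}\min(L,|z-z_0|)\,dx+\int_0^t\!\!\int_{A_\la(s)\cap S}|u_z|\,dx\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(z)=(L-|z-z_0|)_+$. Since $A_\mu(t)\subset A_\la(t)$ and $2\mu t=2\la t+L$,
\[
\int_{A_\mu(t)}\chi(z+2\mu t)\,dx\leq\int_{A_\la(t)}\chi(z+2\la t+L)\,dx .
\]
Apply \eqref{transport} at level $\mu$ with $\chi$, and at level $\la$ with $\chi(\cdot+L)$. For $0\leq s\leq t$, the functions $\chi(z+2\mu s)$ and $\chi(z+2\la s+L)$ are supported in $S$, and $|\chi'|\leq1$. Hence
\[
\int_{A_\mu\cap S}\chi(z)\,dx\leq\int_{A_\la\cap S}\chi(z+L)\,dx+2\int_0^t\!\!\int_{A_\la(s)\cap S}|u_z|\,dx\,ds .
\]
It remains to insert $\chi(z)=L-\min(L,|z-z_0|)$ and $\chi(z+L)\leq\min(L,|z-z_0|)$, and to divide by $2$.
\end{proof}

\subsection{A priori estimates: viscous case}
Let $U$ be the solution of Lemma \ref{local}, and let $T\leq T^*$ be finite. In the next two lemmas, ``bounded'' means bounded on $[0,T)$ in terms of $\nu$, the exponents involved, and upper bounds for $T$ and $\|u_0\|_{H^4}+\|B_0\|_{H^3}$. These bounds do not depend on $\kappa$. Put $f=\Pi B^\perp$, so that $\|f\|_2\leq\|\Pi_0\|_\infty E^{1/2}$. Part (a) below follows the method of \cite{Lei,CW}.

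\begin{lemma}\label{visc}
Let $\nu>0$.
\begin{enumerate}
\item[(a)] If $U_0$ is swirl-free, then $\|u\|_{H^1}$ is bounded.
\item[(b)] If $\|u\|_{H^1}\leq K$ on $[0,T)$, then $\|B\|_\infty$ and $\|u\|_{C^{1,\beta}}$ are bounded for each $\beta\in(0,1)$, with a bound depending also on $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Equation \eqref{Om} holds for every $\kappa$. Multiplying it by $\Omega$ and using $\int\frac1r\p_r\Omega^2dx\leq0$, we get
\[
\frac12\frac d{dt}\|\Omega\|_2^2+\nu\|\nabla\Omega\|_2^2\leq\int\Pi^2\p_z\Omega\,dx\leq\nu\|\nabla\Omega\|_2^2+\frac1{4\nu}\|\Pi_0\|_4^4 .
\]
So $\|\Omega\|_2$ is bounded. Next, $\p_t\omega+u\cdot\nabla\omega-\nu\Delta\omega=\Omega u^\perp+\nabla\times f$ gives
\[
\frac12\frac d{dt}\|\omega\|_2^2+\nu\|\nabla\omega\|_2^2\leq\|\Omega\|_2\|u\|_3\|\omega\|_6+\|f\|_2\|\nabla\omega\|_2\leq C(1+\|\omega\|_2)\|\nabla\omega\|_2,
\]
and Gronwall's inequality applies.

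(b) With $\mathbb P$ the Leray projection,
\begin{equation}\label{duh}
u(t)=e^{\nu t\Delta}u_0+\int_0^te^{\nu(t-s)\Delta}\mathbb P\big(f-\dv(u\otimes u)\big)\,ds .
\end{equation}
We use the $L^p$--$L^q$ estimates of the heat kernel repeatedly. As $f$ is bounded in $L^2$ and $u\otimes u$ in $L^3$, $u$ is bounded in $L^8$. Then $u\otimes u$ is bounded in $L^4$, so $u$ is bounded in $L^\infty$. By \eqref{Lp}, $B$ is bounded in $L^\infty$, and $f$ in $L^2\cap L^\infty$. For $2\leq p<\infty$ we obtain
\[
\|\nabla u(t)\|_p\leq C+C\int_0^t(t-s)^{-1/2}(1+\|\nabla u(s)\|_p)\,ds,
\]
so $\|\nabla u\|_p$ is bounded. Finally, $e^{\nu\tau\Delta}\mathbb P$ maps $L^p$ to $C^{1,\beta}$ with norm at most $C\tau^{-(1+\beta)/2-3/(2p)}$ for $\tau\leq T$, which is integrable for large $p$.
\end{proof}

\subsection{A priori estimates: inviscid case}

\begin{lemma}\label{inv}
Let $\nu=\kappa=0$ and let $U_0$ be swirl-free. Then $\|u\|_{H^1}$, $\|B\|_3$ and $\|u_r/r\|_\infty$ are bounded. Moreover, with $C$ bounded in the same sense, for $t<T$ and every bounded Lipschitz function $\vartheta(z)$,
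\begin{equation}\label{locen}
\int\vartheta|U(t)|^2dx\leq\int\vartheta|U_0|^2dx+C\|\vartheta'\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
As observed in \cite{CW}, $\Gamma=\Omega+\Pi$ is transported by $u$. So $\Gamma$ and $\Omega$ are bounded in $L^2\cap L^\infty$. The Biot--Savart inequality $|u_r|/r\leq C|x|^{-2}*|\Omega|$ (see \cite{SY,Dan} and \cite[Section 2.2]{CW}) then bounds $u_r/r$. The field $\omega+B=\Gamma x^\perp$ satisfies $(\p_t+u\cdot\nabla)(\omega+B)=\Gamma u^\perp$, so it is bounded in $L^2$. This bounds $\|u\|_{H^1}$, and \eqref{Lp} bounds $\|B\|_3$.

The density $e=\frac12|U|^2$ satisfies
\[
\p_te+\dv\big((e+\tilde p)u\big)-\tfrac23\p_z\big(\Pi|B|^2\big)=0 .
\]
Since $-\Delta\tilde p=\dv\dv(u\otimes u-B\otimes B)$, we have $\|\tilde p\|_{3/2}\leq C\|U\|_3^2$. Hence the flux is bounded in $L^1$, which gives \eqref{locen}.
\end{proof}

\section{Singularity formation}\label{s3}

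\subsection{The Jacobian of the characteristic flow}
Let $U$ be the smooth solution, and let $X(t,a)$ be the flow of $u-2\Pi e_z$. For $t<T^*$ it is a diffeomorphism of $\R^3$, with $\Pi(t,X)=\Pi_0(a)$ and
\begin{equation}\label{X}
\p_tX=u(t,X)-2\Pi_0(a)e_z,\qquad X(0,a)=a .
\end{equation}
Let $M(t,a)$ solve $\p_tM=\nabla u(t,X)M$ with $M(0)=I$, so that $\det M=1$. Put $w=\int_0^tM^{-1}e_z\,ds$ and $\eta=M^{-T}\nabla\Pi_0$. Differentiating \eqref{X} gives $\nabla_aX=M(I-2w\otimes\nabla\Pi_0)$. Therefore $J=\det\nabla_aX$ satisfies
\begin{equation}\label{J}
0<J=1-2w\cdot\nabla\Pi_0,\qquad\p_tJ=-2\eta_z,\qquad\nabla\Pi(t,X)=\frac\eta J .
\end{equation}
The last identity follows from $(\nabla_aX)^T\eta=J\nabla\Pi_0$. If $a$ is on the axis, then so is $X(t,a)$, and $\eta$ is parallel to $e_z$ by axisymmetry.

\begin{lemma}\label{jac}
Suppose that $T=T^*<\infty$ and $u\in L^\infty(0,T;W^{1,\infty})$. Then $J$ and $\eta$ extend continuously to $[0,T]\times\R^3$, with $|\eta|\simeq|\nabla\Pi_0|$ and $r(X(t,a))\simeq r(a)$. The set $Z=\{a:J(T,a)=0\}$ is compact, nonempty and rotation invariant, and $\nabla\Pi_0\neq0$ on $Z$. If also $u\in L^1(0,T;C^{k+1,\beta})$, with $k\in\{0,1\}$ and $0<\beta<1$, then
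\begin{equation}\label{flat}
J(T,a)\leq C\dist(a,Z)^{k+\beta}.
\end{equation}
\end{lemma}

\begin{proof}
The matrices $M$ and $M^{-1}$ are bounded and extend continuously, and $|u_r|\leq r\|\nabla u\|_\infty$. This gives the first assertions. By \eqref{J}, $J=1$ where $\nabla\Pi_0=0$, and $J\to1$ uniformly as $|a|\to\infty$. If $Z$ were empty, $J$ would have a positive lower bound and $\nabla\Pi$ would be bounded, contrary to Lemma \ref{local}.

Under the last hypothesis, the standard H\"older estimates for the ODE \eqref{X} bound $\nabla_aX$ in $C^{k,\beta}$, uniformly in $t$. So $J(T,\cdot)\in C^{k,\beta}$. This function is nonnegative and vanishes on $Z$, so for $k=1$ its gradient vanishes there as well. This proves \eqref{flat}.
\end{proof}

\subsection{Viscous case}

\begin{proof}[Proof of Theorem \ref{B}(i)]
Suppose that there is such a solution. It satisfies \eqref{hyp} with $T=\infty$. By Lemma \ref{level}, the Sobolev inequality $\|u\|_6\leq\|\nabla u\|_2$ and \eqref{energy},
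\[
\int_0^t\!\!\int_{A_\la(s)}|u_z|\,dx\,ds\leq|A_\la|^{5/6}\int_0^t\|\nabla u\|_2\,ds\leq|A_\la|^{5/6}\Big(\frac{Et}{2\nu}\Big)^{1/2}.
\]
So \eqref{main} with $S=\R^3$ gives
\begin{equation}\label{vir}
\alpha t\leq\int_{A_\la}\min\big(2(\mu-\la)t,|z-z_0|\big)\,dx+|A_\la|^{5/6}\Big(\frac{Et}{2\nu}\Big)^{1/2}.
\end{equation}
By dominated convergence the right side is $o(t)$ as $t\to\infty$. This contradicts $\alpha>0$.

Now let $U_0$ be swirl-free. If there were exactly one weak solution in $L^\infty_{\loc}([0,\infty);H^m)$, it would be invariant under rotations about the axis and under the reflection $x_2\mapsto-x_2$. These invariances force it to be swirl-free, which we have just excluded for $m\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The smooth solution satisfies \eqref{vir} for $t<T^*$. By Young's inequality,
\[
\alpha t\leq D+\frac{\alpha t}2+\frac{|A_\la|^{5/3}E}{4\nu\alpha},
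\]
which gives \eqref{life}. Uniqueness is Lemma \ref{ws}, and the bounds in the swirl-free case are Lemma \ref{visc}.

It remains to prove \eqref{blow}, and we may assume $\frac32<m<2$. Write $T=T^*$, and suppose that $\|u\|_{H^1}+\|B\|_{H^m}$ is bounded on $[0,T)$. By Lemma \ref{visc}(b), $B$ is bounded and $u$ is bounded in $C^{1,\beta}$ for every $\beta<1$. Hence Lemma \ref{jac} applies.

\emph{Step 1: $Z$ lies on the axis.} Otherwise $Z$ contains a circle $\gamma$ of positive radius. Take a small tubular neighbourhood $\mathcal N$ of $\gamma$ on which $|\nabla\Pi_0|\geq c$. The sets $X(t,\mathcal N)$ lie in a fixed compact set away from the axis. There $\Pi$ is a function of two variables, and the embedding $H^{3/2}(\R^2)\subset W^{1,4}(\R^2)$ gives
\[
c\int_{\mathcal N}J(t,a)^{-3}da\leq\int_{X(t,\mathcal N)}|\nabla\Pi|^4dx\leq C\|B(t)\|_{H^{3/2}}^4\leq C .
\]
By Fatou's lemma $J(T,\cdot)^{-3}$ is integrable on $\mathcal N$. But \eqref{flat} with $k=0$ and $\beta=\frac23$ gives $J(T,a)^{-3}\geq c\dist(a,\gamma)^{-2}$, which is not integrable.

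\emph{Step 2: improved regularity of $u$.} For $a\in Z$ the vector $\eta(t,a)$ is parallel to $e_z$ and does not vanish on $[0,T]$. Since $J$ goes from $1$ to $0$, \eqref{J} shows that $\eta_z>0$. By compactness, $\eta_z\geq c>0$ on $[0,T]\times\mathcal N$ for an open neighbourhood $\mathcal N$ of $Z$. Thus $J(t,a)\geq2c(T-t)$ on $\mathcal N$, while $J$ has a positive lower bound outside $\mathcal N$. Hence
\[
\|\nabla\Pi(t)\|_\infty\leq C(T-t)^{-1}.
\]
The force $f=-\Pi^2(x_1,x_2,0)$ is bounded, and $|\nabla f|\leq C(|B||\nabla\Pi|+\Pi^2)$. So $\|f(t)\|_{C^{\beta'}}\leq C(T-t)^{-\beta'}$ for $0<\beta'<1$, and $f-u\cdot\nabla u\in L^1(0,T;C^{\beta'}\cap L^2)$. For $\beta<\beta'$ and $\tau\leq T$, the operator $e^{\nu\tau\Delta}\mathbb P$ maps $C^{\beta'}\cap L^2$ to $C^{2,\beta}$ with norm at most $C\tau^{-1+(\beta'-\beta)/2}$. By \eqref{duh}, $u\in L^1(0,T;C^{2,\beta})$ for every $\beta<1$.

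\emph{Step 3: the contradiction.} Let $\beta=(m-\frac12)^{-1}<1$, and fix $a_0\in Z$. For small $\rho>0$ and $a=a_0+\rho e_1$, \eqref{J} and \eqref{flat} with $k=1$ give
\[
\p_z\Pi(t,X(t,a))=\frac{\eta_z}{J}\geq\frac c{\rho^{1+\beta}+T-t}.
\]
The radius of $X(t,a)$ is continuous in $\rho$ and comparable to $\rho$. So there is $r_0>0$, independent of $t$, such that
\[
\sup_z\p_zb_\theta(t,r,z)\geq cr^{-\beta}\qquad\text{whenever }(T-t)^{1/(1+\beta)}\leq r\leq r_0 .
\]
On the line, $H^m\subset C^{1,m-3/2}$, and therefore $\|g'\|_{L^\infty}\leq C\|g\|_{L^\infty}^{1-\beta}\|g\|_{H^m}^\beta$. As $b_\theta$ is bounded, $\|b_\theta(t,r,\cdot)\|_{H^m(\R)}\geq c/r$ for these $r$. Consequently
\[
\|B(t)\|_{H^m}^2\geq c\int_0^\infty\|b_\theta(t,r,\cdot)\|_{H^m(\R)}^2\,r\,dr\geq c\int_{(T-t)^{1/(1+\beta)}}^{r_0}\frac{dr}r .
\]
The right side tends to infinity as $t\to T$, a contradiction.
\end{proof}

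\subsection{Inviscid case}

\begin{proof}[Proof of Theorem \ref{C}(i)]
Uniqueness is Lemma \ref{ws}. By \eqref{main} with $S=\R^3$ and the Cauchy--Schwarz inequality, $\alpha t\leq D+t(|A_\la|E)^{1/2}$ for $t<T^*$. This gives the bound on the lifespan.

Suppose that $T=T^*<\infty$ and that $\|U\|_{H^m}$ is bounded on $[0,T)$, where we may assume $\frac52<m\leq3$. The field $Y=\omega+B$ satisfies $\p_tY+u\cdot\nabla Y=Y\cdot\nabla u$, also in the presence of swirl. The Kato--Ponce commutator and product estimates give
\[
\frac d{dt}\|Y\|_{H^m}\leq C\big(\|u\|_{H^m}\|Y\|_{H^m}+\|Y\|_\infty\|\nabla u\|_{H^m}\big)\leq C(1+\|Y\|_{H^m}),
\]
because $\|Y\|_\infty$ is bounded and $\|\nabla u\|_{H^m}\leq C\|Y-B\|_{H^m}$. So $u$ is bounded in $H^{m+1}\subset C^{2,\beta}$, with $\beta=m-\frac52$.

Fix $a_0\in Z$. Since $r|\nabla\Pi|\leq C|\nabla B|$ is bounded, \eqref{J} gives $J(T,a)\geq c\,r(a)$ near $a_0$. Thus $a_0$ is on the axis, and $J(T,a_0+\rho e_1)\geq c\rho$ for small $\rho>0$. This contradicts \eqref{flat} with $k=1$.
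\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
Consider $V_0=(0,\Theta x^\perp)$, with $0\not\equiv\Theta\in C_c^\infty$ nonnegative and axisymmetric. Choose $0<\la<\mu<\max\Theta$ with $|\{\Theta=\la\}|=0$. In this proof $A_\la,\alpha,D,E$ refer to $V_0$, with $z_0=0$. Replacing $\Theta$ by $\Theta(x/\ell)$ multiplies $\alpha$ by $\ell^3$ and $(|A_\la|E)^{1/2}$ by $\ell^4$. Multiplying $\Theta,\la,\mu$ by a constant does not affect \eqref{crit}. So we can arrange that $V_0$ satisfies \eqref{crit} and is as small as we like in $H^\infty$. Fix $t$ so large that $\Theta$ is supported in $\{|z|\leq4\mu t\}$ and
\begin{equation}\label{tlarge}
\alpha t>D+t(|A_\la|E)^{1/2}.
\end{equation}

It suffices to show that, for any $U_0\in\mathcal X$ and all large $h$, the pair $U_0+V_0(\cdot-he_z)$ is an interior point of $\{T^*<\infty\}$. If not, there are $h_n\to\infty$ and global smooth solutions $U^n$ with data in $\mathcal X$ such that
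\[
\|U^n_0-U_0-V_0(\cdot-h_ne_z)\|_{H^4}\to0 .
\]
On $\{z\geq h_n/2\}$ we then have $U_0^n-V_0(\cdot-h_ne_z)\to0$ in $L^2$, and $\Pi^n_0-\Theta(\cdot-h_ne_z)\to0$ uniformly.

Let $S_n=\{|z-h_n|\leq4\mu t\}$. Take $\vartheta_n(z)\in[0,1]$ equal to $0$ for $z\leq h_n/2$ and to $1$ for $z\geq h_n-4\mu t$, with $|\vartheta_n'|\leq C/h_n$. The constant in \eqref{locen} and the measures $|A^n_\la|\leq\la^{-2}\|\Pi_0^n\|_2^2$ are bounded uniformly in $n$. So \eqref{locen} and \eqref{transport}, applied with $\vartheta_n$, give uniformly for $0\leq s\leq t$
\[
\int_{S_n}|u^n(s)|^2dx\leq E+o(1),\qquad|A^n_\la(s)\cap S_n|\leq|A_\la|+o(1).
\]
Also $|A_\mu^n\cap S_n|\geq|A_\mu|-o(1)$ and $\int_{A^n_\la\cap S_n}|z-h_n|\,dx\leq D+o(1)$. Apply \eqref{main} to $U^n$ with $z_0=h_n$ and $S=S_n$, and let $n\to\infty$. We obtain $\alpha t\leq D+t(|A_\la|E)^{1/2}$, contrary to \eqref{tlarge}.
\end{proof}

\subsection{Data without symmetry}

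\begin{proof}[Proof of Corollary \ref{D}]
Let $\mathcal S_N$ be the set of divergence free data having a weak solution on $[0,1/N)$ with $\sup_t\|U(t)\|_{H^m}\leq N$. By Baire's theorem it suffices to show that each $\mathcal S_N$ is closed and has empty interior.

The set $\mathcal S_N$ is closed under weak limits of sequences in $H^m$. Indeed, the corresponding solutions have time derivatives bounded in $H^{-1}$, so a subsequence converges in $C_tL^2_{\loc}$ to a solution of \eqref{weak} with the same bound. The limit satisfies \eqref{energy} with equality, since $U\in L^\infty_t(H^1\cap L^\infty)$ and $\p_tU\in L^\infty_tH^{-1}$.

Suppose that $\mathcal S_N$ contains the ball of radius $\e$ about some $U_0$. By translation invariance it contains $U_0(\cdot+he_z)+V_0$ for all $h$ and all $\|V_0\|_{H^m}<\e$. Letting $h\to\infty$, we see that it contains the ball of radius $\e$ about $0$.

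For $m>\frac72$ this is excluded by \cite[Theorem B*]{JO2}. That theorem shows that, for any $\e,\delta>0$, there is no bounded solution map from the compactly supported data of $H^m$ norm less than $\e$ into $L^\infty(0,\delta;H^{m-1}\times H^m)$.

For $m\leq\frac72$, take a real axisymmetric Schwartz function $\Theta$ with $\p_z\Theta(0)=1$ and Fourier support in $\{1<|\xi|<2\}$. Let
\[
u_0=0,\qquad\Pi_0=n^{-3/4}\sum_{k=1}^n2^{-k}\Theta(2^kx).
\]
By orthogonality $\|B_0\|_{H^{7/2}}\leq Cn^{-1/4}$, while $\p_z\Pi_0(0)=n^{1/4}$. We now argue on the axis, as in \cite{CW}. By Lemma \ref{visc} or Lemma \ref{inv}, $|u_r/r|\leq K$ for $t<\min(1,T^*)$, with $K$ independent of $n$. On the axis $\p_t\eta_z=-\p_zu_z\,\eta_z=2(u_r/r)\eta_z$. So \eqref{J} gives
\[
0<J(t,0)\leq1-2te^{-2K}n^{1/4},
\]
and $T^*\to0$ as $n\to\infty$. By Theorem \ref{A} or Theorem \ref{C}(i), these data are not in $\mathcal S_N$ for large $n$, although they tend to $0$ in $H^m$.
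\end{proof}

\section{Global solutions}\label{s4}

\subsection{Viscous case}\label{s41}

\begin{proof}[Proof of Theorem \ref{B}(ii)]
We use vanishing diffusion. Let $U^\kappa$ solve \eqref{ext} with $0<\kappa\leq1$. By Lemmas \ref{local} and \ref{visc}, on finite intervals of existence $u^\kappa$ is bounded in $H^1\cap W^{1,\infty}$, and $B^\kappa,\Pi^\kappa$ are bounded in $L^2\cap L^\infty$, uniformly in $\kappa$. We drop the superscript for the moment.

These solutions are global. To see this, write the Hall terms as $\p_z(\Pi B)$ and $\p_z\Pi^2$. For an integer $s\geq3$ and a multi-index $|\gamma|\leq s$, use
\[
\|[\p^\gamma,u\cdot\nabla]g\|_2\leq C\big(\|\nabla u\|_\infty\|g\|_{H^s}+\|g\|_\infty\|\nabla u\|_{H^s}\big)
\]
and $\|g_1g_2\|_{H^s}\leq C\|(g_1,g_2)\|_\infty\|(g_1,g_2)\|_{H^s}$. With $N=\|(u,B,\Pi)\|_{H^s}$ we obtain
\[
\frac12\frac d{dt}N^2+\nu\|\nabla u\|_{H^s}^2+\kappa\|\p_z(B,\Pi)\|_{H^s}^2\leq CN\big(N+\|\nabla u\|_{H^s}+\|\p_z(B,\Pi)\|_{H^s}\big).
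\]
Hence $N$ stays finite on finite intervals.

Next, Kato's inequality gives, in the sense of distributions,
\begin{gather*}
(\p_t+u\cdot\nabla-\kappa\p_z^2)|\Pi|-\p_z(\Pi|\Pi|)\leq0,\\
(\p_t+u\cdot\nabla-\kappa\p_z^2)|\nabla\Pi|-2\p_z(\Pi|\nabla\Pi|)\leq\|\nabla u\|_\infty|\nabla\Pi| .
\end{gather*}
Integrate against $(1+r^2)^{1/2}\exp(-\e(1+|x|^2)^{1/2})$. For $\e\leq1$, the gradient and the second $z$-derivative of this weight are bounded by a fixed multiple of the weight. Applying Gronwall's inequality and letting $\e\to0$, we find that $\int(1+r)(|\Pi|+|\nabla\Pi|)\,dx$ is bounded on finite intervals, uniformly in $\kappa$. Thus $B^\kappa$ is bounded in $W^{1,1}\cap L^\infty$.

By the equations, $\p_tU^\kappa$ is bounded in $H^{-4}$. So along a sequence $\kappa\to0$, $U^\kappa$ converges in $C([0,T];L^2_{\loc})$ for every $T$. The limit is swirl-free and satisfies \eqref{weak}. It satisfies \eqref{energy} and the asserted bounds by lower semicontinuity. Finally,
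\[
\|B(\cdot+y)-B\|_2^2\leq2|y|\,\|B\|_\infty\|B\|_{BV},
\]
which bounds $B$ in $H^m$ for every $m<\frac12$.
\end{proof}

\subsection{Inviscid case}
We adapt the constrained maximization of Fraenkel and Berger \cite{FB} for vortex rings, in the five-dimensional form of Ni \cite{Ni}, and obtain compactness from symmetry as in Lions \cite{Lio}. The Lagrange multiplier is removed by a dilation.

\begin{proof}[Proof of Theorem \ref{C}(iii)]
\emph{Step 1: the nonlinearity.} Fix a bounded nondecreasing $g\in C^\infty(\R)$ with $g=0$ on $(-\infty,0]$ and $g>0$ on $(0,\infty)$. For $\tau\geq0$ and $s\in\R$, the equation
\begin{equation}\label{P}
P=g(s-\tau P)
\end{equation}
has a unique solution $P(\tau,s)$, because $P\mapsto P-g(s-\tau P)$ has derivative at least $1$. The function $P$ is smooth, $0\leq P\leq g(s)$, and $P>0$ exactly when $s>0$. For $y=(y',z)\in\R^4\times\R$, $r=|y'|$ and $v\in\R$, put
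\[
h(y,v)=2g\big(r^2(v-1)\big)-P\big(r^2,r^2(v-1)\big),\qquad H(y,v)=\int_1^vh(y,\sigma)\,d\sigma .
\]
Then $h$ is smooth, bounded, nonnegative and independent of $z$. It vanishes for $v\leq1$, and it is positive when $v>1$ and $r>0$.

\emph{Step 2: a maximizer.} We maximize $I(\varphi)=\int_{\R^5}H(y,\varphi)\,dy$ over the functions $\varphi(r,z)$ in the closed unit ball of $\dot H^1(\R^5)\subset L^{10/3}(\R^5)$. Since $0\leq h\leq C|v|^{7/3}$, the functional $I$ is $C^1$ and its supremum is finite. The supremum is positive, because the ball contains unbounded positive functions.

Let $\varphi_n$ be a maximizing sequence, with weak limit $\varphi$. Taking absolute values and Steiner symmetrizations in $z$ does not decrease $I$ or increase the norm. So we may assume that $\varphi_n\geq0$ is even in $z$ and nonincreasing in $|z|$. The sets $\{\varphi_n>\frac12\}$ have bounded measure, so $w_n=(\varphi_n-\frac12)_+$ is bounded in $H^1(\R^5)$. For a unit lattice cube $Q$, let $m_Q=|Q\cap\{\varphi_n>1\}|$. The Sobolev inequality on $Q$ gives $m_Q^{3/5}\leq C\|w_n\|_{H^1(Q)}^2$. Summing over the cubes that meet $\{|y|>R\}$, we get
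\[
|\{\varphi_n>1\}\cap\{|y|>R\}|\leq C\sup_Qm_Q^{2/5},
\]
where the supremum is over the same cubes. Each of them has at least $N(R)$ disjoint copies, obtained by rotating in $y'$ or translating towards $z=0$, where $N(R)\to\infty$. Each copy meets $\{\varphi_n>1\}$ in measure at least $m_Q$. Hence the supremum tends to $0$ as $R\to\infty$, uniformly in $n$.

Since $H\leq C(v-1)_+$, H\"older's inequality shows that the part of $I(\varphi_n)$ coming from $\{|y|>R\}$ is uniformly small. With Rellich's theorem, $I(\varphi_n)\to I(\varphi)$. So $\varphi$ is a maximizer.

As $I(\varphi)>0$, we have $I'(\varphi)\varphi>0$, so the Lagrange multiplier is positive. Thus for some $\ell>0$,
\[
-\Delta_y\varphi=\ell^2h(y,\varphi)\qquad\text{in }\R^5,
\]
first against symmetric test functions, and then against all test functions by averaging. The right side is in $L^1\cap L^\infty$, so its Newtonian potential $\varphi$ is continuous and tends to $0$ at infinity. The right side is therefore compactly supported. By elliptic regularity $\varphi$ is smooth, and $|\nabla^k\varphi|\leq C_k(1+|y|)^{-3-k}$.

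\emph{Step 3: the travelling wave.} Define smooth axisymmetric functions on $\R^3$ by
\[
\Phi(r,z)=\varphi(r/\ell,z/\ell),\qquad\psi=r^2(\Phi-1),\qquad\Pi=P(r^2/\ell^2,\psi/\ell^2),
\]
and let $u_0=\nabla\times(\Phi x^\perp)$ and $B_0=\Pi x^\perp$. Then $U_0\in\mathcal X$. Since $\Omega=-(\p_r^2+\frac3r\p_r+\p_z^2)\Phi$, Step 2 and \eqref{P} give
\begin{equation}\label{GS}
\Omega+\Pi=2g(\psi/\ell^2),\qquad\Pi=g\big((\psi-r^2\Pi)/\ell^2\big).
\end{equation}
Both $\Omega$ and $\Pi$ are compactly supported, and $\Pi\not\equiv0$ because $\Phi>1$ somewhere.

With $j=\nabla\times B_0$ we have
\[
u_0-2e_z=\tfrac1r(-\p_z\psi\,e_r+\p_r\psi\,e_z),\qquad j=\tfrac1r\big(-\p_z(r^2\Pi)\,e_r+\p_r(r^2\Pi)\,e_z\big),
\]
and $j\cdot\nabla\Pi=2\Pi\p_z\Pi$. So \eqref{GS} implies
\[
(u_0-2e_z)\cdot\nabla(\Omega+\Pi)=0,\qquad(u_0-2e_z)\cdot\nabla\Pi-2\Pi\p_z\Pi=0 .
\]
These are \eqref{Pi} and \eqref{Om}, with $\nu=0$, for $U(t,x)=U_0(x-2te_z)$. They are the induction equation and the curl of the momentum equation, so $U$ solves \eqref{hmhd}. Finally, $\e U(\e t,x)$ is a solution for every $\e>0$, which gives arbitrarily small waves.
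\end{proof}

\end{document}
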